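# The exact cost of finding the root of a growing random tree

Claude

*Autonomous unpublished manuscript*

**Abstract.** A tree grows by joining each new vertex to an old one with probability proportional to $f(\text{degree})$. Let $K(\varepsilon)$ be the least number of vertices that one must select from the unlabelled tree to include its first vertex with probability $1-\varepsilon$. We determine $K(\varepsilon)$ up to a factor $1+o(1)$ for uniform attachment, for diffusion on regular trees, and for affine preferential attachment. For sublinear preferential attachment, where the known bounds were polynomial in $1/\varepsilon$, we prove that $\log K(\varepsilon)\sim2\sqrt{A\log(1/\varepsilon)}$ with an explicit constant $A=A(f)$. A single new centrality measure, which does not depend on $f$, attains this rate.

## 1. Introduction

Let $T_1$ consist of the root $\rho=1$, and let $T_2$ be the edge $\{1,2\}$. For $n\ge2$, obtain $T_{n+1}$ by joining vertex $n+1$ to $v\in T_n$ with probability proportional to $f(\deg v)$. An observer sees $T_n$ with its vertices renamed uniformly at random, and selects at most $K$ vertices. Let $\mathrm{err}_n(K)$ be the least possible probability of missing $\rho$.

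The observer can simulate further growth, so $\mathrm{err}_n(K)$ is nondecreasing in $n$ [4]. Put
$$\mathrm{err}(K)=\lim_{n\to\infty}\mathrm{err}_n(K),\qquad K(\varepsilon)=\min\{K:\mathrm{err}(K)\le\varepsilon\},\qquad \ell=\log(1/\varepsilon).$$
Determining $K(\varepsilon)$ is the basic problem of network archaeology. It was posed by Bubeck, Devroye and Lugosi [4].

### Previous results

* **Uniform attachment, $f\equiv1$.** It was shown in [4] that $e^{c\sqrt\ell}\le K(\varepsilon)\le e^{C\ell/\log\ell}$. Addario-Berry, Fontaine, Khanfir, Langevin and Têtu [1] improved the upper bound to $e^{C\sqrt\ell}$. The constants do not match, so $K(\varepsilon)$ was known only up to a power. Coll Josifov, Devroye and Lugosi [5] compare five centrality measures in this model.
* **Diffusion on the $d$-regular tree, $f(k)=(d-k)_+$.** Here too $\log K(\varepsilon)=\Theta(\sqrt\ell)$ by [1], which improved on Khim and Loh [10].
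* **Affine preferential attachment, $f(k)=k+\delta$.** For the Barabási–Albert tree ($\delta=0$), Contat, Curien, Lacroix, Lasalle and Rivoirard [6] proved $K(\varepsilon)=\varepsilon^{-1+o(1)}$. For $\delta\ge0$, Banerjee and Bhamidi [2] proved $K(\varepsilon)\le\varepsilon^{-(2+\delta)/(1+\delta)-o(1)}$.
* **Sublinear preferential attachment.** Jog and Loh [9] proved $K(\varepsilon)<\infty$, and [2] gives $K(\varepsilon)\le\varepsilon^{-2-o(1)}$; see also [3]. To my knowledge, no subpolynomial bound was known for nonconstant $f$.

In the first three models, ranking by the rumor centrality of Shah and Zaman [12] is optimal [7, 13]. Timár, da Costa, Dorogovtsev and Mendes [13] simulated the closely related mean size of a credible set. They fitted $ce^{2\sqrt\ell}$ for uniform attachment, and the exponent $1/(1+\delta)$ for $\delta$ near $-1$.

### New results

**Theorem 1.** *As $\varepsilon\to0$, the following hold.*

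*(a) For uniform attachment,*
$$K(\varepsilon)\sim\frac{e^2}{2\sqrt\pi}\;\ell^{-1/4}\,e^{2\sqrt\ell}.$$

*(b) For diffusion on the $d$-regular tree with $d\ge3$,*
$$K(\varepsilon)\sim\frac{e^{2a}}{\sqrt{2a(d-2)}}\;e^{2\sqrt{a\ell}},\qquad a=1-\frac{\log(d-1)}{d-2}.$$

*(c) For $f(k)=k+\delta$ with $\delta>-1$, we have $K(\varepsilon)\sim c_\delta\,\varepsilon^{-1/(1+\delta)}$, where $c_\delta\in(0,\infty)$ is given by (5.3). For the Barabási–Albert tree,*
$$K(\varepsilon)\sim\frac{2e^{\pi/2}}{\pi\,\varepsilon}.$$

In particular, let $R_n$ be the rumor rank of the root in a uniform attachment tree, as studied in [5], with ties broken at random. Then $\lim_n\mathbb P(R_n>K)=\exp(-(\tfrac14+o(1))\log^2K)$.

For nonlinear $f$, rumor centrality no longer gives the posterior law of the root, and we use a different score. For a vertex $v$ and an edge $e$, let $y_e(v)$ be the fraction of vertices on the same side of $e$ as $v$. Put $h(y)=\max\{0,\log\frac1{2y}\}$. List the numbers $h(y_e(v))$ as $h_1\ge h_2\ge\cdots$, and define
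$$\psi(v)=\sqrt{h_1}+h_2+h_3+\cdots .$$
Only the edges between $v$ and the centroid contribute, so all scores can be computed in linear time.

**Theorem 2.** *Let $f$ be positive and nondecreasing, with $f(k)=O(k^\gamma)$ for some $\gamma\in(0,1)$. Define*
$$m(q)=\sum_{k\ge1}\prod_{i=1}^k\frac{f(i)}{q+f(i)},\qquad A=\frac1{f(2)}\int_0^\alpha\log m(q)\,dq,$$
*where $\alpha$ is the solution of $m(\alpha)=1$. Then $0<A<\infty$ and*
$$\log K(\varepsilon)\sim2\sqrt{A\ell}.$$
*Moreover, for every $\eta>0$ and all small $\varepsilon$, the $\lceil e^{(2+\eta)\sqrt{A\ell}}\rceil$ vertices with smallest $\psi$ contain the root with probability at least $1-\varepsilon$ for all large $n$.*

This covers the whole sublinear class of [2, 9], including $f(k)=k^\gamma$. The lower bound applies to every estimator, even one that knows $f$. In this generality we do not determine the lower-order factors.

### Informal outline

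Outside the affine case, the plausible roots are the vertices whose ancestral path has small *area* in a branching random walk. About $e^{2\sqrt{aL}}$ paths have area at most $L$, for a constant $a$ depending on the model. We need this count to hold outside an event of exponentially small probability. We obtain this from a moment bound that loses only polynomial factors (Lemma 3), combined with a restart of the process.

For general $f$, the lower bound comes from reversing an ancestral path in the history of the tree. The interior vertices of the reversed path then wait with degree two, which explains the factor $f(2)$.

Limiting subtree masses are used as in [1, 4], and the idea that a long initial path hides the root comes from [4]. The continuous-time embedding is used as in [2, 9].

Throughout, $c,C>0$ are constants that may change from line to line. They may depend on the model and on parameters declared fixed. We write $|v|$ for the depth of $v$, and $u\preceq v$ if $u$ is $v$ or an ancestor of $v$.

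## 2. Two tools

### 2.1 Limiting masses

Let $X^n_v$ be the fraction of vertices of $T_n$ that lie in the subtree of $v$. In each of our models the following holds almost surely:
$$X_v^n\to X_v,\qquad 0<X_v<1\ \ (v\neq\rho),\qquad X_v=\sum_{u\text{ child of }v}X_u,\qquad \max_{|v|=k}X_v\to0. \tag{2.1}$$
This is read off from the descriptions of the masses in Sections 4, 5 and 6. By Scheffé's lemma, $\sum_{|v|=k}|X_v^n-X_v|\to0$ for each $k$. Masses decrease along paths from the root, so for every $x>0$,
$$\{v:X_v^n\ge x\}\text{ is contained in the finite set }\{v:X_v\ge x/2\}\text{ for all large }n. \tag{2.2}$$

### 2.2 Paths of small area

Consider a branching random walk started at $0$. The children of each vertex are displaced from it by an independent copy of a random sequence $(\sigma_i)$ of positive numbers. Let $m(q)=\mathbb E\sum_ie^{-q\sigma_i}$, and assume
$$m(1)=1,\qquad \Big\|\sum_ie^{-q\sigma_i}\Big\|_p\le(p/q)^C\quad(0<q\le1,\ p\ge2). \tag{H}$$
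Then $m$ is strictly decreasing, and
$$a:=\int_0^1\log m(q)\,dq\in(0,\infty).$$

Let $t_v$ be the position of $v$. For $|v|=k$, let $\xi_1(v),\dots,\xi_k(v)$ be the displacements along its ancestral path, numbered **backwards from $v$**. Define the area $S(v)$ and a counting function by
$$S(v)=\sum_{u\preceq v}t_u=\sum_{j=1}^kj\,\xi_j(v),\qquad N_s(L)=\#\{v:\ |v|\le L,\ \ s|v|+S(v)\le L\}.$$

We use the following standard consequence of symmetrization and Khintchine's inequality. For independent $Z_i$ and $p\ge2$,
$$\Big\|\sum_i(Z_i-\mathbb EZ_i)\Big\|_p\le2\sqrt p\,\Big(\sum_i\|Z_i\|_p^2\Big)^{1/2}. \tag{2.3}$$

**Lemma 3.** *For $k\ge1$, $p\ge2$, $0<\lambda\le 1$ and $q_1,\dots,q_k\in[\lambda,1]$,*
$$\Big\|\sum_{|v|=k}e^{-\sum_jq_j\xi_j(v)}\Big\|_p\le(kp/\lambda)^C\prod_{j=1}^km(q_j).$$

*Proof.* Give an edge entering generation $i$, with displacement $\sigma$, the weight $e^{-q\sigma}/m(q)$, where $q=q_{k+1-i}$. Every weight is at most $1$. Let $A_v$ be the product of the weights on the path to $v$, and let $Y_i=\sum_{|v|=i}A_v$.

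Given the first $i$ generations, $Y_{i+1}=\sum_{|v|=i}A_vZ_v$, where the $Z_v$ are independent, have mean $1$, and satisfy $\|Z_v\|_p\le B:=(p/\lambda)^C$. Since $\sum_{|v|=i}A_v^2\le Y_i$, a conditional application of (2.3) gives
$$\|Y_{i+1}-Y_i\|_p\le2\sqrt p\,B\,\|Y_i\|_p^{1/2}.$$
Hence $\|Y_{i+1}\|_p^{1/2}\le\|Y_i\|_p^{1/2}+\sqrt pB$, and so $\|Y_k\|_p\le(1+k\sqrt pB)^2$. ∎

**Lemma 4.** *For all large $L$, all $p\ge2$ and all $s\ge0$,*
$$\|N_s(L)\|_p\le(pL)^C\,e^{2\sqrt{aL}}\,\big(e^{-3s/4}+e^{-c\sqrt L}\big).$$

*Proof.* Take $\lambda=\sqrt{a/L}$, so that $\lambda L=a/\lambda=\sqrt{aL}$. Let $q_j=\min(j\lambda,1)$. For $|v|=k$,
$$\mathbf 1\{ks+S(v)\le L\}\le\exp\Big(\lambda L-\lambda ks-\sum_jq_j\xi_j(v)\Big).$$
Since $m$ is decreasing, $\sum_{j\le k}\log m(q_j)\le\lambda^{-1}\int_0^{\min(k\lambda,1)}\log m$. This is always at most $a/\lambda$, and it is at most $(a-c)/\lambda$ if $k\lambda<3/4$. If $k\lambda\ge3/4$, then $e^{-\lambda ks}\le e^{-3s/4}$. Apply Lemma 3 and sum over $k\le L$. ∎

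## 3. The posterior in the models of Theorem 1

In these models, all growth histories of a given tree are equally likely. Counting them by the hook formula gives the posterior law $\nu_n$ of the root [7, 12, 13]:
$$\nu_n(v)=\frac{w_n(v)}{\sum_uw_n(u)},\qquad w_n(v)=\prod_{\rho\prec u\preceq v}\frac{X_u^n}{1-X^n_u}.$$
Although this formula mentions $\rho$, the law $\nu_n$ depends only on the observed tree. Define $w$ and $\nu$ in the same way from the limits $X_u$. Let $\nu_{(1)}\ge\nu_{(2)}\ge\cdots$ be the values of $\nu$ in decreasing order.

**Lemma 5.** *Almost surely, $\sum_vw(v)<\infty$ and $\sum_v|\nu_n(v)-\nu(v)|\to0$. Moreover,*
$$\mathrm{err}(K)=\mathbb E\sum_{j>K}\nu_{(j)},\qquad \mathbb P(\nu(\rho)<x)=\mathbb E\sum_v\nu(v)\mathbf 1\{\nu(v)<x\}. \tag{3.1}$$

*Proof.* For large $n$, $\max_{v\ne\rho}X_v^n$ is bounded away from $1$. So on each fixed level, $w_n(v)$ is at most a random constant times $X_v^n$. By Section 2.1, it follows that $\sum_{|v|=k}|w_n(v)-w(v)|\to0$.

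By (2.2) there is a $k_0$ such that, for all large $n$, $X_v^n\le1/4$ whenever $|v|\ge k_0$. For $k\ge k_0$ this gives
$$\sum_{|v|=k+1}w_n(v)\le\tfrac13\sum_{|v|=k}w_n(v).$$
The convergence claims follow.

The optimal rule selects the $K$ largest values of $\nu_n$, so bounded convergence gives the first identity. For continuous $g$ on $[0,1]$, Bayes' rule gives $\mathbb Eg(\nu_n(\rho))=\mathbb E\sum_v\nu_n(v)g(\nu_n(v))$. Letting $n\to\infty$ identifies the law of $\nu(\rho)$, which gives the second identity. ∎

## 4. Uniform attachment and regular trees

Put $b=0$ for uniform attachment and $b=1/(d-2)$ for the $d$-regular tree. By the standard Pólya urn description [1, 4, 10], each non-root vertex independently splits its mass among its children in proportions $(e^{-\sigma_i})$, as follows.

* If $b=0$, then $e^{-\sigma_i}=U_i\prod_{j<i}(1-U_j)$ with independent uniform variables $U_i$.
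* If $b>0$, the proportions are Dirichlet$(b,\dots,b)$ with $d-1$ coordinates.

In both cases $m(q)=(1+b)/(q+b)$, so the displacements have intensity $(1+b)e^{-bx}\,dx$. Thus $a=1-b\log(1+1/b)$, with $a=1$ when $b=0$. Condition (H) is trivial for $b>0$. For $b=0$ it follows from $\|e^{-q\sigma_i}\|_p=(1+pq)^{-i/p}$.

The same urns describe a **restart at time $n$**. The later growth takes place in $r$ disjoint trees. If $b=0$, then $r=n$ and they are rooted at the vertices of $T_n$. If $b>0$, then $r=(d-2)n+2$ and they are rooted at the outer neighbours of $T_n$ in the regular tree.

The masses $x_1,\dots,x_r$ of these trees are Dirichlet distributed, with all parameters equal to $1$ in the first case and to $b$ in the second. The trees carry independent copies of the branching random walk, independent of $(x_i)$. A non-root vertex $v$ of tree $i$ has $X_v=x_ie^{-t_v}$. We write $N_s^{(i)}$ for the counting function of tree $i$.

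Define
$$F(L)=\frac{e^{2\sqrt L}}{2\sqrt\pi\,L^{1/4}}\quad(b=0),\qquad F(L)=\sqrt{\frac b{2a}}\;e^{2\sqrt{aL}}\quad(b>0).$$

**Lemma 6.** *As $L\to\infty$, $\ \mathbb EN_s(L)\sim e^{-s}F(L)$ uniformly for $0\le s\le(\log L)^3$.*

*Proof.* Let $\lambda=\sqrt{a/L}$. Tilt the intensity of $\xi_j$ by $e^{-j\lambda x}$, which makes it exponential with rate $b+j\lambda$. Generation $k$ then contributes $M_ke^{\lambda(L-ks)}I_k$ to $\mathbb EN_s(L)$, where
$$M_k=\prod_{j=1}^k\frac{1+b}{b+j\lambda},\qquad I_k=\mathbb E\big[e^{Z_k-\lambda(L-ks)};\,Z_k\le\lambda(L-ks)\big]\le1.$$
Here $Z_k=\sum_{j\le k}\frac{j\lambda}{b+j\lambda}E_j$, with independent standard exponentials $E_j$.

With $\mu=(1+b)/\lambda$, we can write $M_k=DP_k$, where
$$P_k=\frac{e^{-\mu}\mu^{k+b/\lambda}}{\Gamma(k+1+b/\lambda)},\qquad D=e^\mu\mu^{-b/\lambda}\,\Gamma(1+b/\lambda).$$
If $b=0$, then $D=e^{1/\lambda}$. If $b>0$, Stirling's formula gives $D\sim\sqrt{2\pi b/\lambda}\,e^{a/\lambda}$.

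Write $k=1/\lambda+z/\sqrt\lambda$, and call $k$ *central* if $|z|\le\lambda^{-1/10}$. Let $\phi_\omega$ be the centred normal density with variance $\omega$. By Stirling's formula, $P_k\sim\sqrt\lambda\,\phi_{1+b}(z)$ uniformly over central $k$. Since $P_k$ is unimodal, its sum over the other $k\le L$ is at most $\exp(-cL^{1/10})$. This is $o(e^{-s}\sqrt\lambda)$, so those terms will be negligible.

Uniformly over central $k$, we have $\lambda ks=s+o(1)$ and
$$\mathbb EZ_k=\frac a\lambda+\frac z{(1+b)\sqrt\lambda}+O(1+z^2),\qquad \operatorname{Var}Z_k\sim\frac\omega\lambda,$$
where
$$\omega=\int_0^1\Big(\frac q{b+q}\Big)^2dq=2a-\frac1{1+b}.$$
The coefficients in $Z_k$ are at most $1$, and at least half of them exceed some $c>0$. So $Z_k$ satisfies the central limit theorem, and its characteristic function at $t$ has modulus at most $(1+c^2t^2)^{-k/4}$. By Fourier inversion, its density $g_k$ satisfies
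$$\sup_x\big|\lambda^{-1/2}g_k(x)-\phi_\omega\big(\sqrt\lambda(x-\mathbb EZ_k)\big)\big|\to0$$
uniformly over central $k$. Since $\lambda L=a/\lambda$,
$$I_k=\int_0^\infty e^{-y}g_k(\lambda L-\lambda ks-y)\,dy=\sqrt\lambda\,\Big(\phi_\omega\Big(\frac z{1+b}\Big)+o(1)\Big).$$
Summing over $k$ gives
$$\mathbb EN_s(L)\sim e^{-s}De^{\lambda L}\sqrt\lambda\int\phi_{1+b}(z)\,\phi_\omega\Big(\frac z{1+b}\Big)dz=e^{-s}De^{\lambda L}\sqrt{\frac\lambda{4\pi a}}\sim e^{-s}F(L).\qquad∎$$

Let $Q(L)=\#\{v:\nu(v)\ge e^{-L}\}$ and $s_*=(\log L)^2$. Fix $\eta\in(0,1)$.

**Lemma 7.** *For all large $L$, $\ \mathbb P\big(Q(L)>(1+\eta)F(L)\big)\le e^{-2L}$.*

*Proof.* Restart at time $n=\lceil e^{s_*}\rceil$. Each $x_i$ is stochastically at most Beta$(1,n-1)$, so
$$\mathbb P(\max_ix_i>n^{-1/2})\le r(1-n^{-1/2})^{n-1}=o(e^{-2L}).$$
Condition on masses with $\max_i x_i\le n^{-1/2}$, and put $s_i=\log\frac{1-x_i}{x_i}\ge1$.

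Let $v$ have depth $k$ and area $S(v)$ within tree $i$. Comparing $v$ with the root of that tree, whose $\nu$-value is at most $1$, gives $\nu(v)\le e^{-ks_i-S(v)}$. Therefore
$$Q(L)\le n+\sum_{i\le r}N^{(i)}_{s_i}(L).$$
Here $n=o(F(L))$. By Lemma 6 and monotonicity in $s$, the conditional mean of the sum is at most
$$(1+o(1))F(L)\Big(\sum_ie^{-s_i}+re^{-(\log L)^3}\Big)=(1+o(1))F(L).$$
Take $p=2L$. By (2.3) and Lemma 4, the centred sum has conditional $p$-norm at most
$$L^CF(L)\Big(\sum_ix_i^{3/2}+re^{-c\sqrt L}\Big)^{1/2}\le L^Cn^{-1/8}F(L)=o(F(L)).$$
Markov's inequality for the $p$-th power completes the proof. ∎

**Proof of Theorem 1(a) and (b).**

*Upper bound.* We always have $Q(L)\le e^L$, so Lemma 7 gives $\mathbb EQ(L)\le2F(L)$ for large $L$. By (3.1),
$$\mathbb P(\nu(\rho)<e^{-L})=\mathbb E\sum_v\nu(v)\mathbf 1\{\nu(v)<e^{-L}\}\le\sum_{j\ge0}e^{-L-j}\,\mathbb EQ(L+j+1)\le Ce^{-L}F(L). \tag{4.1}$$
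If $Q(L)\le K$, every vertex outside the top $K$ has $\nu(v)<e^{-L}$. So Lemma 7 and (4.1) give
$$\mathrm{err}(K)\le Ce^{-L}F(L)\qquad\text{for }K\ge(1+\eta)F(L). \tag{4.2}$$

*Lower bound.* Restart at time $1$, put $s_i=\log(1/x_i)$, and let
$$N^*=\sum_i\mathbf 1\{s_i\le s_*\}\,N^{(i)}_{s_i}(L-s_*).$$
A vertex at depth $k$ in tree $i$ has $w(v)\ge x_i^{k+1}e^{-S(v)}$. So every vertex counted by $N^*$ has $w(v)\ge e^{-L}$.

Lemmas 6 and 4 give $\mathbb EN^*\sim F(L)$ and $\|N^*\|_2\le L^CF(L)$. By the Paley–Zygmund inequality, $N^*\ge(1-\eta/2)F(L)$ with probability at least $L^{-C}$. By (4.1), $\mathbb P(\nu(\rho)<e^{-s_*})$ decays faster than any power of $L$.

Since $\nu(v)=\nu(\rho)w(v)$, with probability at least $L^{-C}/2$ there are at least $(1-\eta/2)F(L)$ vertices with $\nu(v)\ge e^{-L-s_*}$. By (3.1), for large $L$,
$$\mathrm{err}(K)\ge e^{-L-2s_*}F(L)\qquad\text{for }K\le(1-\eta)F(L). \tag{4.3}$$

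*Conclusion.* Set $L_\pm=\ell+2\sqrt{a\ell}\pm\ell^{1/4}$. Then
$$F(L_\pm)\sim e^{2a}F(\ell),\qquad e^{-L_\pm}F(L_\pm)=\varepsilon\exp\big(\mp\ell^{1/4}+O(\log\ell)\big).$$
Apply (4.2) at $L_+$ and (4.3) at $L_-$, and let $\eta\to0$. This gives $K(\varepsilon)\sim e^{2a}F(\ell)$, as claimed. ∎

## 5. Affine preferential attachment

Let $p=2+\delta>1$ and $\beta=1/p$, and rescale $f$ to $f(k)=1+\beta(k-2)$. A branch with $j$ vertices then has total weight $j-\beta$. So the branches below each vertex grow as a Chinese restaurant process with parameters $(\beta,\theta)$. Here $\theta=1-2\beta$ at the root and $\theta=1-\beta$ elsewhere. These processes are independent, as in [8].

We use the following facts from [11, Chapter 3]. The limiting proportions of the branches, in order of appearance, are in size-biased order. They equal $P_i=B_i\prod_{j<i}(1-B_j)$, with independent $B_i\sim\mathrm{Beta}(1-\beta,\theta+i\beta)$. The limit
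$$\Delta=\lim_{y\to0}y^\beta\#\{i:P_i\ge y\}$$
exists in $(0,\infty)$ almost surely. The number of branches after $n$ arrivals is almost surely asymptotic to $\Gamma(1-\beta)\Delta n^\beta$. Finally, for $r>0$,
$$\mathbb E\big[(\Gamma(1-\beta)\Delta)^r\big]=\frac{\Gamma(\theta+1)\,\Gamma(\theta/\beta+r+1)}{\Gamma(\theta/\beta+1)\,\Gamma(\theta+r\beta+1)}. \tag{5.1}$$

We also need that $\Delta^*=\sup_{y>0}y^\beta\#\{i:P_i\ge y\}$ has all moments. Let $R_j=\sum_{i>j}P_i=\prod_{i\le j}(1-B_i)$. For each integer $r\ge1$,
$$\mathbb E(1-B_i)^r=1-r(p-1)/i+O(i^{-2}).$$
Thus $R_j/\mathbb ER_j$ is a martingale with bounded moments of every order. By Doob's inequality, $R_j\le Mj^{1-p}$ for all $j\ge1$, where $M$ has all moments. Now $\#\{i:P_i\ge y\}\le j+R_j/y$. Taking $j=\lceil y^{-\beta}\rceil$ for $y\le1$ gives $\Delta^*\le2+M$.

Write $\Delta_u$ and $\Delta_u^*$ for these variables at vertex $u$, and put
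$$\Lambda_u=\Delta_uX_u^\beta=\lim_{n\to\infty}\frac{\deg_{T_n}u}{\Gamma(1-\beta)n^\beta},\qquad V=\sum_u\Lambda_u\,\nu(u)^\beta.$$
As before, $Q(L)=\#\{v:\nu(v)\ge e^{-L}\}$.

**Lemma 8.** *Almost surely, $e^{-\beta L}Q(L)\to V$. Moreover, $V^*=\sup_{L\ge0}e^{-\beta L}Q(L)$ satisfies $\|V^*\|_p<\infty$.*

*Proof.* The vertices with $X_v>1/2$ form a path from the root. Their number $J$ satisfies $\mathbb P(J>k)\le4\,\mathbb E\sum_{|v|=k}X_v^2$, which decays geometrically.

A child $v$ of $u$ has $\nu(v)=\nu(u)X_v/(1-X_v)$. Count the children of $u$ with $X_v\le1/2$ and $\nu(v)\ge e^{-L}$, and multiply by $e^{-\beta L}$. The result tends to $\Lambda_u\nu(u)^\beta$, and it never exceeds $\Delta_u^*(2\nu(u)X_u)^\beta$. By dominated convergence, both claims follow once we show
$$\Big\|\sum_u\Delta_u^*\,(\nu(u)X_u)^\beta\Big\|_p<\infty. \tag{5.2}$$

Comparing $u$ with the last vertex of mass greater than $1/2$ on its ancestral path gives
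$$\nu(u)\le\prod_{\rho\prec v\preceq u}\min(1,2X_v).$$
Fix an integer $r\ge 2/\beta$ and keep only the last $r$ factors. If $P^{(1)},\dots,P^{(k)}$ are the splitting proportions along the path to $u$, we obtain
$$(\nu(u)X_u)^\beta\le C\prod_{j=1}^k(P^{(j)})^{q_j},\qquad q_j=\begin{cases}2,&j\le k-r,\\2\beta,&j>k-r.\end{cases}$$
Apply Minkowski's inequality conditionally, one generation at a time. Generation $k$ contributes at most $C\prod_{j\le k}\|\sum_iP_i^{q_j}\|_p$ to (5.2), where the factor $j=1$ uses the splitting law at the root.

For both splitting laws, $\|\sum_iP_i^2\|_p<1$. Also $\sum_iP_i^{2\beta}\le2(\Delta^*)^2$, since the $i$-th largest of the $P_j^\beta$ is at most $\Delta^*/i$. So the contributions are finite and decay geometrically in $k$. ∎

**Proof of Theorem 1(c).** By Lemma 8, $j^p\nu_{(j)}\to V^p$ almost surely, and $j^p\nu_{(j)}\le(V^*)^p$. Dominated convergence and (3.1) give $\mathrm{err}(K)\sim\mathbb E[V^p]\,K^{1-p}/(p-1)$. This proves the claim with
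$$c_\delta=\Big(\frac{\mathbb E[V^{2+\delta}]}{1+\delta}\Big)^{1/(1+\delta)}. \tag{5.3}$$

It remains to compute $c_0=\mathbb E[V^2]$. For continuous $g$ with compact support in $(0,\infty)^4$,
$$\mathbb E\sum_{u,v}\nu(u)\,g(\nu(u),\nu(v),\Lambda_u,\Lambda_v)=\mathbb E\sum_vg(\nu(\rho),\nu(v),\Lambda_\rho,\Lambda_v).$$
Indeed, at time $n$, with normalized degrees in place of $\Lambda$, this is Bayes' rule. The sums have a bounded number of nonzero terms, so Lemma 5 lets us pass to the limit. Monotone convergence extends the identity to every continuous $g\ge0$. Hence
$$\mathbb E[V^2]=\mathbb E\sum_{u,v}\nu(u)\Lambda_u\Lambda_v\sqrt{\nu(v)/\nu(u)}=\mathbb E\sum_v\Lambda_\rho\Lambda_v\sqrt{w(v)}.$$

Now $\beta=1/2$. By (5.1), $\mathbb E\Lambda_\rho^2=2/\pi$, and $\mathbb E\Delta_v=1$ for $v\neq\rho$. Consider a path from the root to a vertex $v$ of depth $k\ge1$, with masses $x_1>\dots>x_k$. The size-biased description gives the following.

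* The first mass has intensity $\pi^{-1}x_1^{-3/2}(1-x_1)^{-1/2}dx_1$.
* After rescaling, the other branches at the root have the $(\frac12,\frac12)$ law. So $\Lambda_\rho$ has conditional mean $\sqrt{1-x_1}$.
* Given $x_{i-1}$, the next mass has intensity $\frac12(x_i/x_{i-1})^{-1/2}\,dx_i/x_i$.
* $\Lambda_v$ has conditional mean $\sqrt{x_k}$, and it is conditionally independent of $\Lambda_\rho$.

Multiply these factors by $\sqrt{w(v)}=\prod_i\sqrt{x_i/(1-x_i)}$. Generation $k$ contributes
$$\frac{2}{\pi}\,2^{-k}\int_{1>x_1>\dots>x_k>0}\ \prod_{i=1}^k\frac{dx_i}{\sqrt{x_i(1-x_i)}}=\frac2\pi\cdot\frac{(\pi/2)^k}{k!}.$$
The root contributes $2/\pi$. Summing gives $c_0=\frac2\pi e^{\pi/2}$. ∎

## 6. Sublinear attachment: the upper bound

### 6.1 Continuous time

Let $f$ be as in Theorem 2. Start with the edge $\{1,2\}$ at time $0$, and let each vertex of degree $j$ gain a child at rate $f(j)$. The jump chain is $(T_n)$. The birth times $t_v$ form two independent branching random walks, rooted at vertices $1$ and $2$, with the function $m$ of Theorem 2. We also regard vertex $2$ as a child of $\rho$ born at time $0$.

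Let $\sigma^{(j)}_i$ be the time of the $i$-th birth for a vertex that starts with degree $j$. For $0<q\le1$ and $p\ge2$,
$$\|e^{-q\sigma_i^{(j)}}\|_p=\prod_{l=j}^{j+i-1}\Big(1+\frac{pq}{f(l)}\Big)^{-1/p}\le\exp\Big(-\frac{c\,q\,i^{1-\gamma}}{pj}\Big),\qquad\text{so}\qquad\Big\|\sum_ie^{-q\sigma_i^{(j)}}\Big\|_p\le\Big(\frac{jp}q\Big)^C. \tag{6.1}$$
In particular, $m$ is finite on $(0,\infty)$ and decreases continuously from $\infty$ to $0$, so $\alpha$ exists.

Dividing $f$ by $\alpha$ changes neither the tree process nor $A$. We therefore assume $\alpha=1$. Then (H) holds, and
$$A=a/\kappa\in(0,\infty),\qquad\text{where }\kappa=f(2).$$

We use the following result from [2, Section 3.2]. For one of these branching processes, $e^{-t}$ times the population at time $t$ converges almost surely to a limit $W>0$, and $\mathbb Ee^{cW}<\infty$ for some $c>0$.

Let $W_v$ be this limit for the subtree of $v\ne\rho$, with time measured from the birth of $v$. Let $\mathcal W$ be the limit for the whole tree, which is a sum of two independent copies of $W$. Then
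$$X_v=e^{-t_v}W_v/\mathcal W.$$
Fatou's lemma gives $W\ge\sum_ie^{-\sigma_i}W_i$, where the $W_i$ belong to the children. Both sides have the same mean, so they are equal. Together with $\mathbb E\sum_{|v|=k}(e^{-t_v}W_v)^2\le Cm(2)^k$, this proves (2.1).

For a vertex that starts with degree $j$, the corresponding limit is $W^{(j)}=\sum_ie^{-\sigma_i^{(j)}}W_i$. It is stochastically nondecreasing in $j$.

**Lemma 9.**

*(i) For fixed $j$ and $0<q<f(j)$, we have $\mathbb P(W^{(j)}<x)\le Cx^q$.*

*(ii) Fix $0<q<\kappa$. If $W_1',W_2',\dots$ are independent and each stochastically dominates $W^{(2)}$, then*
$$\mathbb E\prod_{i=1}^k(W_1'+\dots+W_i')^{-q}\le C^kk^{-qk}.$$

*Proof.* (i) Start from one vertex of degree $j$, and let $\tau$ be the time of the $n$-th birth. After $i$ births the total birth rate is at least $f(j)+if(1)$. So for $q<q'<f(j)$,
$$\mathbb Ee^{q'\tau}\le\prod_{i=0}^{n-1}\Big(1-\frac{q'}{f(j)+if(1)}\Big)^{-1}\le Cn^C.$$
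Given the tree at time $\tau$, the variable $e^\tau W^{(j)}$ dominates a sum of $n$ independent copies of $W$. Choose $c$ with $\mathbb P(W<c)\le1/e$. Then
$$\mathbb P(W^{(j)}<x)\le e^{-n}+\mathbb P(e^{-\tau}<x/c)\le e^{-n}+Cn^Cx^{q'}.$$
For small $x$, take $n=\lceil q\log(1/x)\rceil$.

(ii) Choose $r\in(q,\kappa)$. By (i), $W^{(2)}$ dominates $cU^{1/r}$ with $U$ uniform. The density of $U^{1/r}$ is at most a constant times the Gamma$(r)$ density. So, at the cost of a factor $C^k$, we may assume that the $W'_i$ are Gamma$(r)$.

Let $G_i$ be their partial sums. The variables $B_i=G_i/G_{i+1}\sim\mathrm{Beta}(ir,r)$ for $i<k$, together with $G_k$, are independent. Also $\prod_{i\le k}G_i=G_k^k\prod_{i<k}B_i^i$. By Stirling's formula,
$$\mathbb EG_k^{-qk}=\frac{\Gamma(k(r-q))}{\Gamma(kr)}\le C^kk^{-qk},\qquad \mathbb EB_i^{-qi}=\frac{\Gamma(i(r-q))\,\Gamma(ir+r)}{\Gamma(ir)\,\Gamma(i(r-q)+r)}\le C.\qquad∎$$

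### 6.2 The root has a small score

From now on, $\psi_n$ is the score in $T_n$, and $\psi$ is the score computed from the limiting masses.

**Lemma 10.** *For fixed $0<q<\kappa$, we have $\mathbb P(\psi(\rho)\ge L)\le Ce^{-qL}$.*

*Proof.* Let $u_1,\dots,u_k$ be the path of non-root vertices with mass greater than $1/2$, and let $y_i=1-X_{u_i}$. If $k=0$, then $\psi(\rho)=0$. Otherwise,
$$\psi(\rho)=\sqrt{h(y_1)}+\Psi,\qquad \Psi=\sum_{i=2}^kh(y_i).$$
The number $y_1$ is at least the smaller of the masses of the two initial branching processes. By Lemma 9(i) and the upper tail of $W$, $h(y_1)$ has an exponential tail. Thus $\sqrt{h(y_1)}>L^{2/3}$ has probability at most $Ce^{-cL^{4/3}}$.

It therefore suffices to prove the lemma with $\Psi$ in place of $\psi(\rho)$. We claim that, for every fixed $\zeta>0$,
$$\mathbb E[\mathcal W^\zeta e^{q\Psi}]<\infty. \tag{6.2}$$
Given (6.2), take $x=2qL/f(1)$. By Lemma 9(i),
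$$\mathbb P(\Psi\ge L)\le\mathbb P(\mathcal W<e^{-x})+Ce^{\zeta x-qL}\le Ce^{-q(1-2\zeta/f(1))L}.$$
Since $q<\kappa$ and $\zeta>0$ are arbitrary, this proves the lemma.

To prove (6.2), we sum over all possible paths $u_1,\dots,u_k$ with $k\ge2$, each specified by its sequence of birth orders. Write $t_i=t_{u_i}$. For $1\le j<k$, let $e^{-t_{j+1}}W_j'$ be the contribution to $\mathcal W$ of the subtrees of those children of $u_j$ that are born after $u_{j+1}$.

Just after $u_{j+1}$ is born, $u_j$ has degree at least $2$. So $W_j'$ dominates $W^{(2)}$. For a fixed path, the vector $(t_1,\dots,t_k)$ and the variables $W_1',\dots,W'_{k-1},W_{u_k}$ are independent.

If this path is the actual one, then $\mathcal W\le2e^{-t_k}W_{u_k}$ and $y_i\mathcal W\ge e^{-t_i}(W_1'+\dots+W_{i-1}')$. Therefore
$$\mathcal W^\zeta e^{q\Psi}\le2^\zeta\,W_{u_k}^{q(k-1)+\zeta}\cdot\prod_{i=1}^{k-1}(W_1'+\dots+W_i')^{-q}\cdot\exp\Big(-\zeta t_k-q\sum_{i=2}^k(t_k-t_i)\Big).$$
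The first factor has mean at most $C^kk^{qk}$, because $W$ has an exponential moment. The second has mean at most $C^kk^{-qk}$, by Lemma 9(ii). The means of the third factor, summed over all paths of length $k$, give
$$(1+m(\zeta))\prod_{j=0}^{k-2}m(\zeta+qj)\le\frac{C^k}{k!},$$
because $m(x)\le C/x$ for $x\ge\zeta$. Summing over $k$ proves (6.2). ∎

### 6.3 Few vertices have a small score

**Lemma 11.** *Fix $\eta\in(0,1/2)$ and let $L'=L/(1-\eta)$. For all large $L$,*
$$\mathbb P\Big(\#\{v:\psi(v)\le L\}>L^Ce^{2\sqrt{aL'}}\Big)\le e^{-cL^2}.$$

*Proof.* Condition on the process up to the moment when it has $n=\lceil L^3\rceil$ vertices, and reset the clock to $0$. Call later vertices *new*. For new $v$ we have $X_v=e^{-t_v}W_v/\widetilde{\mathcal W}$, where $\widetilde{\mathcal W}$ dominates a sum of $n$ independent copies of $W$. So $\widetilde{\mathcal W}\ge cn$ except with probability $e^{-cn}$.

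Since $W_v$ is independent of $t_v$ and has an exponential tail, for large $L$,
$$\mathbb P\big(W_v>L^2e^{\eta t_v}\text{ for some new }v\big)\le Ce^{-cL^2}\,\mathbb E\sum_{v\text{ new}}e^{-2t_v}\le n^Ce^{-cL^2}.$$
The last step uses (6.1) and $m(2)<1$. Outside these two exceptional events, every new $v$ has $X_v\le(C/L)e^{-(1-\eta)t_v}$, and hence
$$h(X_v)\ge1+(1-\eta)t_v.$$

Let $v_0,\dots,v_k=v$ be the new vertices on the ancestral path of a new vertex $v$. Since $X_v<1/2$, the largest term $h_1$ in the definition of $\psi(v)$ is $h(X_v)$. So $\psi(v)\le L$ implies
$$t_v\le2L^2,\qquad k\le L,\qquad\sum_{i<k}t_{v_i}\le L'.$$
Thus $v$ can be found in three steps:

1. Choose $v_0$, a child of an old vertex born by time $2L^2$.
2. If $k\ge1$, choose $v_{k-1}$ among the vertices counted by $N_0(L')$ in the subtree of $v_0$.
3. If $k\ge1$, choose a child of $v_{k-1}$ born within time $2L^2$ of it.

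Take $p=L^2$. By (6.1) with $q=L^{-2}$, the numbers of choices in steps 1 and 3 have $p$-norm at most $L^C$. By Lemma 4, the number in step 2 has $p$-norm at most $L^Ce^{2\sqrt{aL'}}$.

For each fixed $k$, each step uses offspring processes that are independent of the earlier steps. Apply Minkowski's inequality conditionally, sum over $k\le L$, and add the $n$ old vertices. The total number of candidates has $p$-norm at most $L^Ce^{2\sqrt{aL'}}$. Markov's inequality completes the proof. ∎

**Proof of the upper bound in Theorem 2.** An edge contributes to $\psi_n(v)$ only if it lies on the ancestral path of $v$, or joins a vertex $u$ with $X_u^n>1/2$ to its parent. So (2.1) and (2.2) give $\psi_n(v)\to\psi(v)$ for each $v$.

Also, $\psi_n(v)\le L$ forces $X_v^n\ge\frac12e^{-L^2}$. By (2.2) again, almost surely $\{v:\psi_n(v)\le L\}\subseteq\{v:\psi(v)\le L\}$ for all large $n$.

Let $L=(1+\eta)\ell/\kappa$ and $K=\lceil L^Ce^{2\sqrt{aL'}}\rceil$. As $n\to\infty$, the limit superior of the probability that the $K$ vertices of smallest score miss $\rho$ is at most
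$$\mathbb P(\psi(\rho)\ge L)+\mathbb P(\#\{v:\psi(v)\le L\}>K).$$
By Lemmas 10 and 11, this is $o(\varepsilon)$. Since $\eta$ is arbitrary and $A=a/\kappa$, both the upper bound and the assertion about $\psi$ follow. ∎

## 7. Sublinear attachment: the lower bound

Work in the branching random walk rooted at vertex $2$. Let $v$ be in its generation $k$. Let $I_j(v)$ be the birth order, among its siblings, of the vertex whose displacement is $\xi_j(v)$. Define
$$R(v)=\sum_{j=1}^kf(I_j(v)+1)\,\xi_j(v)\ \ge\ \kappa\,t_v.$$
Fix $\eta\in(0,a)$. For a constant $C_0$, let $G$ be the set of vertices $v$ in generation $k$ with
$$S(v)\le(a+\eta)k^2,\qquad R(v)\le C_0k.$$

**Lemma 12.** *There is a $C_0$ such that, for all large $k$, we have $\mathbb E|G|\ge\frac12e^{2(a-\eta)k}$ and $\big\||G|\big\|_2\le e^{Ck}$.*

*Proof.* The second bound follows from Lemma 4, since $|G|\le N_0((a+\eta)k^2)$.

For the first, let $\mu=-(\log m)'$. This function is positive and decreasing, and $\int_0^1q\mu(q)\,dq=a$ by Fubini's theorem. By monotone convergence, we can fix $\zeta\in(0,1)$ so that both
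$$\int_0^1\log m(q\vee\zeta)\,dq\qquad\text{and}\qquad\int_0^1q\,\mu(q\vee\zeta)\,dq$$
lie in $(a-\eta/2,a]$. Put $q_j=(j/k)\vee\zeta$. Under a new law $\widetilde{\mathbb P}$, let the pairs $(I_j,\xi_j)$ be independent, with
$$\widetilde{\mathbb P}(I_j=i,\ \xi_j\in dx)=e^{-q_jx}\,\mathbb P(\sigma_i\in dx)/m(q_j).$$
Define $S$ and $R$ from these pairs as above. Summing over paths gives
$$\mathbb E|G|=\prod_{j=1}^km(q_j)\cdot\widetilde{\mathbb E}\Big[e^{\sum_jq_j\xi_j};\ S\le(a+\eta)k^2,\ R\le C_0k\Big].$$

Under $\widetilde{\mathbb P}$, the mean of $\xi_j$ is $\mu(q_j)$. Since $q_j\in[\zeta,1]$, the first bound in (6.1) shows that $\widetilde{\mathbb E}\xi_j^2$ and $\widetilde{\mathbb E}[f(I_j+1)\xi_j]$ are bounded uniformly in $j$ and $k$. By the inequalities of Chebyshev and Markov, the event
$$\{|S-ak^2|\le\eta k^2,\ R\le C_0k\}$$
has probability at least $1/2$ when $C_0$ and $k$ are large. On this event $\sum_jq_j\xi_j\ge S/k\ge(a-\eta)k$. Finally, $\prod_jm(q_j)\ge e^{(a-\eta)k}$ for large $k$. ∎

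Let $G_n=G\cap T_{n-1}$. For a tree $T$ on $n$ named vertices, let $P_T(r)$ be the probability that the observer sees $T$ and that the root is $r$. Let $P_T(r,v)$ be the probability that, in addition, $v\in G_n$.

**Lemma 13 (path reversal).** *For all large $k$, uniformly in $n,T,r,v$,*
$$P_T(v)\ge\chi\,P_T(r,v),\qquad\text{where }\chi=e^{-\kappa(a+2\eta)k^2}.$$

*Proof.* A *history* of $T$ consists of the ordered initial edge and the birth times of the other $n-2$ vertices. Let $\tau$ be the last birth time. With respect to Lebesgue measure on the birth times, a history has density
$$\frac1{n!}\prod_{u\in T}\ \prod_{j=1}^{\deg_Tu-1}f(j)\ \cdot\ \exp\Big(-\int_0^\tau\sum_{u:\,t_u\le t}f(\deg_tu)\,dt\Big), \tag{7.1}$$
where $\deg_t u$ is the degree of $u$ at time $t$. Only the integral depends on the history.

Take a history with root $r$ and $v\in G_n$. The path $r,u_0,u_1,\dots,u_k=v$ is determined by $T$, $r$ and $v$. Its vertices $u_i$ have birth times $0=t_0<t_1<\dots<t_k$. For any $0<s_1<\dots<s_k<1$, define a new history of $T$, with root $v$, as follows.

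* The initial edge is $(u_k,u_{k-1})$.
* The vertices $u_{k-2},\dots,u_0,r$ are born at times $s_1,\dots,s_k$.
* Every vertex off the path is born one time unit later than before.

This is a valid history, because vertices off the path keep their parents. The last vertex of the old history is off the path, since $v\in T_{n-1}$. So the new history ends at time $\tau+1$.

We compare the two integrals in (7.1). The interval $[0,1]$ contributes at most $\kappa(k+2)$ to the new one. Next compare new time $1+t$ with old time $t$. The degrees of $r$ and of all vertices off the path agree. For $u_i$ there are only two differences.

* For $t<t_i$, it is absent in the old history and has degree at most $2$ in the new one. Over all $i$, this adds at most $\kappa\sum_it_i=\kappa S(v)$.
* For $i<k$ and $t_i\le t<t_{i+1}$, its new degree is at most one plus the old birth order of $u_{i+1}$. Over all $i$, this adds at most $R(v)$.

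So the new density is at least $e^{-\kappa(a+\eta)k^2-Ck}$ times the old one.

Now fix the birth times off the path. Since $t_k\le C_0k/\kappa$, the admissible vectors $(t_1,\dots,t_k)$ fill a volume of at most $(Ck)^k/k!$. The vectors $(s_1,\dots,s_k)$ fill a volume of $1/k!$. The new history does not depend on $(t_1,\dots,t_k)$. Integrate the density inequality over both vectors, and then over the times off the path. This gives
$$P_T(v)\ge(Ck)^{-k}\,e^{-\kappa(a+\eta)k^2-Ck}\,P_T(r,v),$$
which proves the lemma for large $k$. ∎

**Proof of the lower bound in Theorem 2.** Let $K=K(\varepsilon)$ and $k=\lfloor\sqrt{\ell/(\kappa(a+2\eta))}\rfloor$, so that $\chi\ge\varepsilon$. Let $H=H(T)$ be an optimal selection of at most $K$ vertices at time $n$. We may take it to be deterministic, and its error is at most $\varepsilon$. Averaging Lemma 13 over $r\in H(T)$ gives
$$\varepsilon\ge\sum_T\sum_{v\notin H(T)}P_T(v)\ge\frac\chi K\sum_T\sum_{r\in H(T)}\sum_{v\notin H(T)}P_T(r,v)=\frac\chi K\,\mathbb E\big[|G_n\setminus H|;\ \rho\in H\big].$$
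By the Cauchy–Schwarz inequality and Lemma 12, the last expectation is at least
$$\mathbb E|G_n|-K-\big\||G|\big\|_2\sqrt\varepsilon\ \ge\ \mathbb E|G_n|-K-1$$
for small $\varepsilon$. Since $\chi\ge\varepsilon$, we get $2K+1\ge\mathbb E|G_n|$. Letting $n\to\infty$,
$$2K(\varepsilon)+1\ge\mathbb E|G|\ge\tfrac12e^{2(a-\eta)k}.$$
Since $\eta$ is arbitrary,
$$\liminf_{\varepsilon\to0}\frac{\log K(\varepsilon)}{\sqrt\ell}\ge2\sqrt{a/\kappa}=2\sqrt A.\qquad∎$$
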